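\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
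\allowdisplaybreaks[1]

\title[The Perfect--Mirsky conjecture in large dimension]{Spectral Gaps of Doubly Stochastic Matrices: The Perfect--Mirsky Conjecture in Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of all eigenvalues of $n\times n$ doubly stochastic matrices for every sufficiently large $n$. It is the union of the regular polygons spanned by the $k$-th roots of unity, $k\le n$, as Perfect and Mirsky conjectured in 1965. Their conjecture was known to hold for $n\le4$ and to fail for $n=5$. We also classify the extremal matrices: a boundary point of this set inside the unit disc is an eigenvalue only of matrices that have a two-term circulant as a direct summand.

As a consequence, we obtain the optimal lower bound for the spectral gap of a large regular digraph in every direction of the complex plane. Under an eigenmap assumption, which covers vertex-transitive digraphs, the bound holds in every dimension.
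\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and related works}
Let $G$ be a finite digraph with adjacency matrix $A$ and out-degree matrix $D$, and let
\[
 P=D^{-1}A
\]
be its normalized adjacency matrix. The eigenvalues of $P$ lie in the closed unit disc. For an eigenvalue $\lambda=|\lambda|e^{2\pi i\theta}$, we call $1-|\lambda|$ a \emph{spectral gap in direction $\theta$}. It measures how slowly the random walk forgets an oscillation of frequency $\theta$. This article determines how small such a gap can be when $G$ is regular.

For undirected graphs only the directions $0$ and $1/2$ occur, and they give the upper and lower spectral gaps. Breuillard, Green, Guralnick and Tao~\cite[Appendix~E]{BGGT} observed that, on nonbipartite Cayley graphs of bounded degree, expansion keeps the spectrum away from $-1$. Ding, Hu, Liu and Zhou~\cite{DHLZ} recently gave a sharp quantitative form of this phenomenon. They showed that the $m$-th lower gap of a nonnegative symmetric matrix is at least a quarter of its $m$-th upper gap. They also extended gap bounds from Cayley and vertex-transitive graphs to walk-regular graphs, where vector-valued eigenfunctions of constant length take the place of the group. Their work is the starting point of ours. We ask what survives when the matrix is not symmetric and the group is replaced by regularity alone.

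Without any regularity, the location of the eigenvalues is the subject of a question of Kolmogorov on stochastic matrices. It was answered in part by Dmitriev and Dynkin~\cite{DD} and in full by Karpelevich~\cite{Kar}. Regular digraphs correspond to doubly stochastic matrices, and for these the question has remained open. Write
\[
 \Omega_n=\{\lambda\in\C:\lambda\text{ is an eigenvalue of an $n\times n$ doubly stochastic matrix}\}
\]
and
\[
 \omega_k=e^{2\pi i/k},\qquad \Pi_k=\conv\{1,\omega_k,\ldots,\omega_k^{k-1}\}.
\]
The polygon $\Pi_k$ consists of the eigenvalues of random walks on the cyclic group $\Z_k$. Perfect and Mirsky~\cite{PM} conjectured that there are no other eigenvalues:
\begin{equation}\label{eq:PM}
 \Omega_n=\Pi_1\cup\Pi_2\cup\cdots\cup\Pi_n .
\end{equation}
They proved this for $n\le3$, and Levick, Pereira and Kribs~\cite{LPK} proved it for $n=4$. Mashreghi and Rivard~\cite{MR} found a counterexample for $n=5$. Harlev, Johnson and Lim~\cite{HJL} gave computational evidence that \eqref{eq:PM} holds again for several larger values of $n$. They also proposed the \emph{Boundary Conjecture}, which says that the boundary of $\Omega_n$ is attained by convex combinations of at most two permutation matrices. We know of no $n\ge6$ for which \eqref{eq:PM} had been decided.

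\subsection{The eigenvalue region of doubly stochastic matrices}
Our main result shows that the conjecture has only finitely many exceptions.

\begin{theorem}[The Perfect--Mirsky conjecture in large dimension]\label{thm:main}
There is an absolute constant $n_0$ such that
\[
 \Omega_n=\Pi_1\cup\Pi_2\cup\cdots\cup\Pi_n\qquad\text{for every }n\ge n_0 .
\]
\end{theorem}

The constant $n_0$ is effective, but we have not computed it, and the dimensions $6\le n<n_0$ are not settled here. We deduce Theorem~\ref{thm:main} from a classification of the extremal matrices. Let $R_k$ be the cyclic shift on $\C^{\Z_k}$, given by $(R_kf)(l)=f(l+1)$.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $n\ge n_0$, and let $\lambda$ be an eigenvalue of an $n\times n$ doubly stochastic matrix $P$. Suppose that $|\lambda|<1$ and that $\lambda$ is not an interior point of any of $\Pi_3,\ldots,\Pi_n$. Then there are integers $j,k$ with $n/2<k\le n$ and a number $0<p<1$ such that
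\[
 \lambda=(1-p)\omega_k^{j}+p\,\omega_k^{j+1}
\]
and, after a simultaneous permutation of rows and columns,
\[
 P=\bigl((1-p)R_k^{j}+pR_k^{j+1}\bigr)\oplus P' .
\]
Here $P'$ is doubly stochastic, and is absent if $k=n$.
\end{theorem}

In particular, the Boundary Conjecture of~\cite{HJL} holds for $n\ge n_0$.

The proof has three steps. First, we show that the coordinates of a near-extremal eigenvector contain an outer ring of $k\ge cn$ points of almost equal modulus, separated from the other points by a gap. Second, we write $P$ as an average of permutations and attach an integer winding number to those that preserve the ring. Integrality forces the ring to be very close to a regular $k$-gon. Third, we show that a certain assignment problem on such a ring is solved only by rotations. This removes all error terms and places $\lambda$ exactly in $\Pi_k$.

Invariant convex hulls of eigenvectors go back to Dmitriev and Dynkin~\cite{DD}, and they were used for doubly stochastic matrices in~\cite{LPK}. Adding arguments along cycles is also a classical device; see Kellogg and Stephens~\cite{KS}.

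\subsection{Spectral gap bounds for digraphs}
For $k\ge3$ and $\theta\in\R$, let $t$ be the fractional part of $k\theta$ and put
\begin{equation}\label{eq:gk}
 g_k(\theta)=1-\frac{\cos(\pi/k)}{\cos\bigl(\pi(1-2t)/k\bigr)}.
\end{equation}
This is the distance from $e^{2\pi i\theta}$ to $\Pi_k$, measured along the radius.

\begin{corollary}\label{cor:digraph}
Let $G$ be an Eulerian digraph with degrees $d_x$, and put $N=\sum_xd_x/\gcd_x(d_x)$. If $n\ge\max\{N,n_0\}$, then every eigenvalue $\lambda=|\lambda|e^{2\pi i\theta}$ of $D^{-1}A$ satisfies
\begin{equation}\label{eq:gap}
 1-|\lambda|\ge\min_{3\le k\le n}g_k(\theta).
\end{equation}
\end{corollary}

For a regular digraph, $N$ is the number of vertices. In general it is at most the number of edges. Example~\ref{ex:cayley} shows that \eqref{eq:gap} is optimal in every direction. Example~\ref{ex:wielandt} shows that it fails for general digraphs on $n$ vertices.

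Under an eigenmap assumption like the one in~\cite[Theorem~4.1]{DHLZ}, an elementary argument gives the bound in all dimensions.

\begin{proposition}\label{prop:eigenmap}
Let $P$ be an $n\times n$ doubly stochastic matrix. If $\lambda$ has a unit eigenmap, then $\lambda\in\Pi_n$. In particular, this holds for all normalized adjacency eigenvalues of a vertex-transitive digraph on $n$ vertices.
\end{proposition}

The difficulty in Theorem~\ref{thm:main} is that nothing is assumed about the modulus of the eigenvector.

\subsection{The structure of the paper}
Section~\ref{sec:prelim} fixes notation and recalls standard facts. Section~\ref{sec:moduli} finds the outer ring. Section~\ref{sec:comparison} compares it with a regular polygon and proves Theorems~\ref{thm:rigid} and~\ref{thm:main}. Section~\ref{sec:digraphs} proves Corollary~\ref{cor:digraph} and Proposition~\ref{prop:eigenmap}, and Section~\ref{sec:sharp} gives the examples.

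\subsection{Disclosure of AI assistance}
The results and the text of this paper were produced by an AI system. The proofs use no computer calculation.

\section{Preliminary}\label{sec:prelim}

\subsection{Graph}
Digraphs are finite and may have loops and multiple edges. The entry $A_{xy}$ is the number of edges from $x$ to $y$, and all out-degrees are assumed positive. A digraph is \emph{Eulerian} if the in-degree and the out-degree of each vertex $x$ have a common value $d_x$. It is \emph{regular} if, in addition, $d_x$ does not depend on $x$. We do not assume connectedness.

\subsection{Matrix}
Write $[n]=\{1,\ldots,n\}$. A nonnegative matrix is \emph{doubly stochastic} if all its row sums and column sums equal $1$. We use Birkhoff's theorem in the following form; see~\cite[Section~8.7]{HJ}.

\begin{theorem}[Birkhoff]\label{thm:birkhoff}
For every $n\times n$ doubly stochastic matrix $P$, there is a random permutation $\sigma$ of $[n]$ such that $\mathbb P(\sigma(x)=y)=P_{xy}$ for all $x,y$.
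\end{theorem}

Thus $(Pz)_x=\E z_{\sigma(x)}$ for $z\in\C^n$. We also use two other standard facts~\cite{HJ}. By the Perron--Frobenius theorem, an eigenvalue of modulus $1$ of an $n\times n$ stochastic matrix is a root of unity of order at most $n$. If $U$ is unitary and $f$ is a unit vector, then $\ip f{Uf}$ lies in the convex hull of the eigenvalues of $U$. Inner products are linear in the second variable.

\begin{definition}
A \emph{unit eigenmap} of $P$ for $\lambda$ is a map $u\colon[n]\to\C^r$ such that $Pu=\lambda u$ coordinatewise and $|u(x)|=1$ for all $x$.
\end{definition}

\subsection{Polygons}
\begin{lemma}\label{lem:polygon}
Let $k\ge3$ and $\rho\ge0$. The point $\rho e^{2\pi i\theta}$ lies in $\Pi_k$ if and only if $1-\rho\ge g_k(\theta)$, and it is an interior point if and only if this inequality is strict. If $t$ is the fractional part of $k\theta$, then
\begin{equation}\label{eq:gk-bounds}
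 2\sin\frac{\pi t}{k}\,\sin\frac{\pi(1-t)}{k}\le g_k(\theta)\le\frac{2\pi^2t(1-t)}{k^2\cos(\pi/k)} .
\end{equation}
\end{lemma}

\begin{proof}
The ray through $e^{2\pi i\theta}$ meets the side $[\omega_k^j,\omega_k^{j+1}]$, where $j=\lfloor k\theta\rfloor$. This side has distance $\cos(\pi/k)$ from the origin, and its normal makes the angle $\beta=\pi(1-2t)/k$ with the ray. This proves the first statement. For \eqref{eq:gk-bounds}, use
\[
 g_k(\theta)\cos\beta=\cos\beta-\cos\frac\pi k=2\sin\frac{\pi t}{k}\,\sin\frac{\pi(1-t)}{k}
\]
and $\cos(\pi/k)\le\cos\beta\le1$.
\end{proof}

The letters $C$ and $c$ denote positive absolute constants that may change from line to line. All constants implicit in $O(\cdot)$ are absolute.

\section{The moduli of an extremal eigenvector}\label{sec:moduli}

Throughout this section and the next, $n$ is large and $P,\lambda$ satisfy the hypotheses of Theorem~\ref{thm:rigid}. Write $\lambda=(1-\eps)e^{2\pi i\theta}$. By Lemma~\ref{lem:polygon},
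\begin{equation}\label{eq:hyp}
 0<\eps\le g_k(\theta)\qquad(3\le k\le n).
\end{equation}
Fix an eigenvector $z\in\C^n$ with
\[
 Pz=\lambda z,\qquad r_x:=|z_x|,\qquad \max_xr_x=1 .
\]

\subsection{Reduction to a small rotation}
\begin{lemma}\label{lem:power}
There is an integer $q\ge1$ such that $\mu=\lambda^q$ has the form $|\mu|e^{i\delta}$ with
\begin{equation}\label{eq:mu}
 0<|\delta|\le\frac{2\pi}{n},\qquad 1-|\mu|\le\frac{4\pi|\delta|}{n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ denote the distance to the nearest integer. By Dirichlet's theorem, there is $1\le q\le n$ with $\|q\theta\|\le1/n$. Then $\lambda^q$ has an argument $\delta$ with $|\delta|=2\pi\|q\theta\|$. Apply \eqref{eq:hyp} and \eqref{eq:gk-bounds} with $k=q\lfloor n/q\rfloor>n/2$. Since $t(1-t)\le\|k\theta\|\le(k/q)\|q\theta\|$ and $\cos(\pi/k)\ge1/2$, we obtain
\[
 0<\eps\le\frac{4\pi^2\|q\theta\|}{qk}\le\frac{4\pi|\delta|}{qn}.
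\]
Finally, $1-|\mu|\le q\eps$.
\end{proof}

For the rest of this section put $B=P^q$. This matrix is doubly stochastic, and $Bz=\mu z$.

\subsection{The convex hull}
Let $H=\conv\{z_x:x\in[n]\}$. We call an index $x$ \emph{extreme} if $z_x$ is a vertex of $H$.

\begin{lemma}\label{lem:hull}
There are absolute constants $C_0,c_0>0$ with the following properties.
\begin{enumerate}
\item[(i)] Every extreme index $x$ has $r_x\ge1-C_0/n$.
\item[(ii)] The polygon $H$ has at least $c_0n$ vertices. Every open arc of length $s$ on the unit circle contains the directions of at least $c_0ns^2-1$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $B$ is stochastic, $\mu H\subseteq H$. Choose $x$ with $r_x=1$. The points $\mu^jz_x$, $0\le j\le\lceil2\pi/|\delta|\rceil$, lie in $H$. By \eqref{eq:mu}, they have modulus at least $1-C/n$, and their arguments go around the circle in steps of size at most $2\pi/n$. Hence $H$ contains a disc of radius $1-C_0/n$ about the origin, which proves (i).

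Let $\varrho(\phi)$ be the modulus of the boundary point of $H$ with argument $\phi$. The inclusion $\mu H\subseteq H$ gives
\[
 \psi(\phi):=\log\varrho(\phi)-\log\varrho(\phi-\delta)-\log|\mu|\ge0,
\]
and
\[
 \int_0^{2\pi}\psi(\phi)\,d\phi=-2\pi\log|\mu|\le\frac{C|\delta|}{n}.
\]
The directions of the vertices divide the circle into at most $n$ arcs $I$. On each of them, $\varrho(\phi)$ is a constant multiple of $1/\cos(\phi-\phi_I)$ for some $\phi_I$, so $(\log\varrho)''\ge1$. Suppose $|I|>|\delta|$. The set where both $\phi$ and $\phi-\delta$ lie in $I$ is an interval of length $|I|-|\delta|$. On it, $\psi$ is monotone and $|\psi'|\ge|\delta|$. As $\psi\ge0$,
\[
 \int_I\psi\ge\tfrac12|\delta|\,(|I|-|\delta|)^2 .
\]
Summing gives $\sum_I(|I|-|\delta|)_+^2\le C/n$. Since also $n\delta^2\le C/n$, we conclude that
\[
 \sum_I|I|^2\le\frac Cn .
\]
An open arc containing $N$ vertex directions is covered by at most $N+1$ arcs $I$. By Cauchy--Schwarz, its length satisfies $s^2\le C(N+1)/n$. The same argument for the whole circle bounds the total number of vertices from below.
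\end{proof}

\subsection{A gap in the moduli}
Counting alone gives a gap of length about $\eta/n$ among the moduli in $[1-\eta,1]$. We need a much longer one. The idea is that a thin annulus with few points cannot carry the rotation by $\delta$.

\begin{lemma}\label{lem:gap}
Let $0<\eta\le1/4$ and $K\ge1$. If $n$ is sufficiently large in terms of $\eta$ and $K$, then some open interval of length $K/n$ in $[1-\eta,1]$ contains none of the numbers $r_x$.
\end{lemma}

\begin{proof}
Suppose not. Let $J$ be an integer, to be chosen in terms of $\eta$ and $K$, and let $n$ be large in terms of all three. Divide $\{1-\eta\le|\zeta|\le1\}$, up to finitely many circles, into $J$ disjoint open annuli of width $w=\eta/J$.

The row and column sums of $B$, together with $Bz=\mu z$, give
\[
 \sum_{x,y}B_{xy}|z_y-\mu z_x|^2=(1-|\mu|^2)\sum_xr_x^2\le8\pi|\delta| .
\]
For one of the annuli $\cA$, let $\nu(\cA)$ be the number of $x$ with $z_x\in\cA$. Let $\cE(\cA)$ be the part of the last double sum in which $z_y\in\cA$ or $\mu z_x\in\cA$. The sums of $\nu$ and $\cE$ over all annuli are at most $n$ and $16\pi|\delta|$. Hence we can fix $\cA$ with
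\begin{equation}\label{eq:annulus}
 \nu(\cA)\le\frac{2n}{J},\qquad \cE(\cA)\le\frac{32\pi|\delta|}{J}.
\end{equation}

Put $N=\lceil2n/J\rceil$ and divide the circle into $2N$ equal half-open arcs. At least $N$ of them contain no argument of a point $z_x\in\cA$. In the interior of $N$ such arcs, place translates of a smooth bump function with integral $2\pi/N$, height $O(1)$ and derivative $O(N)$. Let $F$ be the primitive of $1$ minus the sum of these bumps, with $F(0)=0$. Then $F$ is $2\pi$-periodic and
\[
 |F|+|F'|\le C,\qquad |F''|\le CN,\qquad F'(\arg z_x)=1\quad(z_x\in\cA).
\]
Choose a smooth function $0\le f\le1$ that equals $1$ on the middle third of the radial interval of $\cA$, is supported in its middle two thirds, and satisfies $|f'|\le C/w$ and $|f''|\le C/w^2$. Define
\[
 \Phi(re^{i\phi})=f(r)F(\phi).
\]
The Hessian of $\Phi$ on $\R^2$ has norm at most $C(N+w^{-2})\le Cn/J$.

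We estimate $\Sigma=\sum_x\bigl(\Phi(\mu z_x)-\Phi(z_x)\bigr)$ in two ways. Double stochasticity and $Bz=\mu z$ give
\[
 -\Sigma=\sum_{x,y}B_{xy}\bigl[\Phi(z_y)-\Phi(\mu z_x)-\nabla\Phi(\mu z_x)\cdot(z_y-\mu z_x)\bigr].
\]
A bracket vanishes unless $z_y\in\cA$ or $\mu z_x\in\cA$. By Taylor's formula and \eqref{eq:annulus},
\[
 |\Sigma|\le\frac{Cn}{J}\,\cE(\cA)\le\frac{Cn|\delta|}{J^2}.
\]
On the other hand, the terms of $\Sigma$ with $z_x\notin\cA$ vanish for large $n$, because $1-|\mu|=O(n^{-2})$. For $z_x\in\cA$, the bounds \eqref{eq:mu} give
\[
 \Phi(\mu z_x)-\Phi(z_x)=\delta f(r_x)+O\Bigl(N\delta^2+\frac{1-|\mu|}{w}\Bigr)=\delta f(r_x)+O\Bigl(\frac{|\delta|}{J}\Bigr).
\]
There are at most $2n/J$ such terms. Comparing the two estimates and dividing by $|\delta|$, we get
\[
 \sum_xf(r_x)\le\frac{Cn}{J^2}.
\]
By our supposition, the middle third contains $r_x$ for at least $\lfloor wn/(3K)\rfloor\ge\eta n/(4KJ)$ indices $x$. This is a contradiction once $J>4CK/\eta$.
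\end{proof}

\section{Comparison with circulant matrices}\label{sec:comparison}

We now fix a small absolute constant $\eta$ and a large absolute constant $K>C_0$, and then take $n$ large. The requirements on $\eta$ and $K$ will appear in the proofs. The constants $C$ and $O(\cdot)$ in this section do not depend on $\eta$ or $K$.

Let $S$ be the set of indices whose moduli lie above the interval given by Lemma~\ref{lem:gap}, and put $k=|S|$. An index outside $S$ has modulus at most $1-K/n$, so it is not extreme. By Lemma~\ref{lem:hull}, $c_0n\le k\le n$. Hence
\begin{equation}\label{eq:S}
 r_x\ge1-\eta\ge\frac34,\qquad r_y\le r_x-\frac{c_0K}{k}\qquad(x\in S,\ y\notin S).
\end{equation}
Put
\[
 M=\frac1k\sum_{x\in S}r_x^2,\qquad v=\frac1k\sum_{x\in S}(1-r_x)^2,\qquad \kappa=v+\frac1{k^2}.
\]
Then $9/16\le M\le1$, and $\kappa\le\eta^2+k^{-2}$ is as small as we wish.

Let $t$ be the fractional part of $k\theta$. By \eqref{eq:hyp}, $t\ne0$. Theorem~\ref{thm:rigid} is invariant under complex conjugation of $\lambda$, which only reverses the labelling of $\Z_k$. So we may assume that
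\[
 0<t\le\tfrac12 .
\]
No useful lower bound for $t$ is available, and every estimate below must be uniform in $t$.

\subsection{Winding numbers of permutations}
For a permutation $\sigma$ of $[n]$ and $x\in S$, put
\[
 \xi_x=e^{-2\pi i\theta}\,\frac{z_{\sigma(x)}}{z_x},
\]
and define
\[
 Q=\sum_{x\in S}r_x^2|\xi_x-1|^2,\qquad
 L=\sum_{x\in S}\bigl(r_x^2-r_{\sigma(x)}^2\bigr),\qquad
 W=\sum_{x\in S}\im\xi_x .
\]
If $\sigma(S)=S$, then $L=0$. Otherwise \eqref{eq:S} gives $L\ge3c_0K/(4k)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:W}
 |W|\le\tfrac43\sqrt{kQ}.
\end{equation}

Let $\sigma$ be the random permutation of Theorem~\ref{thm:birkhoff}. Then $\E\xi_x=1-\eps$. Expanding the square gives $Q+L=2\sum_{x\in S}r_x^2(1-\re\xi_x)$. Therefore, by \eqref{eq:hyp} and \eqref{eq:gk-bounds},
\begin{equation}\label{eq:means}
 \E W=0,\qquad \E(Q+L)=2kM\eps\le\frac{M\Lambda}{\cos(\pi/k)},\qquad\text{where }\Lambda=\frac{4\pi^2t(1-t)}{k}.
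\end{equation}
In particular, $\E Q\le Ct/k$.

Call a permutation \emph{tame} if $Q+L\le400/k$. We take $K$ so large that $3c_0K/4>400$. Then every tame permutation preserves $S$. For such a permutation, $|\xi_x-1|\le Ck^{-1/2}$, and we can write
\[
 \xi_x=\frac{r_{\sigma(x)}}{r_x}\,e^{i\alpha_x},\qquad |\alpha_x|\le Ck^{-1/2}.
\]
The product of the $\xi_x$ is $e^{-2\pi ik\theta}$. Hence there is an integer $m$, the \emph{winding number} of $\sigma$, such that
\[
 \alpha:=\frac1k\sum_{x\in S}\alpha_x=\frac{2\pi(m-t)}{k}.
\]
We also put
\[
 a_x=r_{\sigma(x)}-r_x,\qquad \beta_x=\alpha_x-\alpha,\qquad \Delta=\sum_{x\in S}\bigl(a_x^2+\beta_x^2\bigr).
\]
Finally, define the \emph{excess} of a permutation by
\[
 X=\begin{cases}
 \dfrac{m(m-1)}{k}+\Delta,&\text{if it is tame},\\[1ex]
 Q+L,&\text{otherwise}.
 \end{cases}
\]
Since $m$ is an integer, $X\ge0$.

\begin{lemma}\label{lem:excess}
We have $\E X\le C\kappa t/k$.
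\end{lemma}

\begin{proof}
Put $b=2\pi(1-2t)/k$ and
\[
 Y=Q+L-MbW-M\Lambda .
\]
By \eqref{eq:means}, $\E Y\le Ct/k^3$. We show that every permutation satisfies
\begin{equation}\label{eq:pointwise}
 Y\ge\tfrac14X-C\kappa Q .
\end{equation}
The lemma then follows by taking expectations, because $\E Q\le Ct/k$ and $\kappa\ge k^{-2}$.

If $\sigma$ is not tame, then $1/k<(Q+L)/400$. By \eqref{eq:W},
\[
 |bW|+\Lambda\le\frac{8\pi}{3}\sqrt{\frac Qk}+\frac{\pi^2}{k}
 \le\Bigl(\frac{8\pi}{60}+\frac{\pi^2}{400}\Bigr)(Q+L)\le\frac12(Q+L).
\]
Thus $Y\ge X/2$.

Now let $\sigma$ be tame. All sums below are over $S$. With $w_x=r_xr_{\sigma(x)}\in[9/16,1]$, we have
\begin{equation}\label{eq:Q}
 Q=\sum a_x^2+2\sum w_x(1-\cos\alpha_x).
\end{equation}
It follows that $\sum a_x^2+\sum\alpha_x^2\le CQ$. Hence
\[
 k\alpha^2\le CQ,\qquad |\alpha|\le\frac Ck,\qquad |\beta_x|\le\frac C{\sqrt k},
\]
and therefore
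\begin{equation}\label{eq:higher}
 \sum|\alpha_x|^3\le\frac{CQ}{k}+\frac{C\Delta}{\sqrt k},\qquad
 \sum\alpha_x^4\le\frac{CQ}{k^2}+\frac{C\Delta}{k}.
\end{equation}

We first bound $Q$ from below. We have $\sum w_x=kM-\frac12\sum a_x^2$. Also $\sum(1-w_x)^2\le4kv$, because $1-w_x\le(1-r_x)+(1-r_{\sigma(x)})$. Using $\sum\beta_x=0$, we obtain
\begin{align*}
 \sum w_x\alpha_x^2
 &=\alpha^2\sum w_x+2\alpha\sum(w_x-1)\beta_x+\sum w_x\beta_x^2\\
 &\ge Mk\alpha^2-\frac{C\Delta}{k^2}-\Bigl(64\,vk\alpha^2+\frac1{16}\sum\beta_x^2\Bigr)+\frac9{16}\sum\beta_x^2 .
\end{align*}
Since $2(1-\cos s)\ge s^2-s^4/12$, the relations \eqref{eq:Q} and \eqref{eq:higher} yield
\begin{equation}\label{eq:Qlower}
 Q\ge Mk\alpha^2+\Bigl(\frac12-\frac Ck\Bigr)\Delta-C\kappa Q .
\end{equation}

Next, $W=\sum(1+a_x/r_x)\sin\alpha_x$, so
\begin{equation}\label{eq:Wexp}
 |W-k\alpha|\le\frac43\sum|a_x||\alpha_x|+\sum|\alpha_x|^3 .
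\end{equation}
Multiply by $|b|\le2\pi/k$. The first resulting sum is at most $\frac18\sum a_x^2+Ck^{-2}\sum\alpha_x^2$, and the second is controlled by \eqref{eq:higher}. Thus
\begin{equation}\label{eq:Wupper}
 |b|\,|W-k\alpha|\le\Bigl(\frac18+\frac Ck\Bigr)\Delta+\frac{CQ}{k^2}.
\end{equation}
The choice of $b$ and $\Lambda$ gives the identity
\[
 k\alpha^2-bk\alpha-\Lambda=\frac{4\pi^2}{k}\bigl[(m-t)^2-(1-2t)(m-t)-t(1-t)\bigr]=\frac{4\pi^2}{k}\,m(m-1).
\]
Combining it with \eqref{eq:Qlower}, \eqref{eq:Wupper} and $L=0$, we get
\[
 Y\ge\frac{4\pi^2M}{k}\,m(m-1)+\Bigl(\frac38-\frac Ck\Bigr)\Delta-C\kappa Q .
\]
This proves \eqref{eq:pointwise} for large $k$.
\end{proof}

The next lemma finds two efficient permutations with winding numbers $0$ and $1$ and takes their quotient. The parameter $t$ cancels in this step.

\begin{lemma}\label{lem:tau}
There are a permutation $\tau$ of $S$ and real numbers $\gamma_x$, $x\in S$, such that
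\[
 \arg z_{\tau(x)}\equiv\arg z_x+\gamma_x\pmod{2\pi},\qquad \sum_{x\in S}\gamma_x=2\pi,
\]
and
\begin{equation}\label{eq:tau}
 \sum_{x\in S}\Bigl(\gamma_x-\frac{2\pi}{k}\Bigr)^2+\sum_{x\in S}\bigl(r_{\tau(x)}-r_x\bigr)^2\le\frac{C\kappa}{k}.
\end{equation}
\end{lemma}

\begin{proof}
For $j=0,1$, let $p_j$ be the probability that $\sigma$ is tame with winding number $j$. Let $\mathcal B$ be the event that neither case occurs. On $\mathcal B$ we have $kX\ge1$ and $kQ\le400kX$, so \eqref{eq:W} gives $|W|\le CkX$. By Lemma~\ref{lem:excess},
\[
 \mathbb P(\mathcal B)+\E\bigl[|W|\mathbf 1_{\mathcal B}\bigr]\le C\kappa t .
\]
Outside $\mathcal B$, the bound \eqref{eq:Wexp} gives $W=2\pi(m-t)+O(Q)$. Since $\E W=0$ and $\E Q\le Ct/k$, it follows that
\[
 p_1(1-t)-p_0t=O\bigl((\kappa+k^{-1})t\bigr).
\]
The left side equals $p_1-t+t\,\mathbb P(\mathcal B)$. For small $\eta$ and large $n$, we therefore have $t/2\le p_1\le5t/4\le5/8$ and $p_0\ge1/4\ge t/2$.

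By Lemma~\ref{lem:excess} again, there are tame permutations $\sigma_0,\sigma_1$, with winding numbers $0$ and $1$, that both satisfy $\Delta\le C\kappa/k$. Let $\tau$ be the restriction of $\sigma_1\sigma_0^{-1}$ to $S$. With superscripts referring to $\sigma_0$ and $\sigma_1$, put
\[
 \gamma_{\sigma_0(x)}=\alpha_x^{(1)}-\alpha_x^{(0)}=\frac{2\pi}{k}+\beta_x^{(1)}-\beta_x^{(0)}.
\]
Since also $r_{\tau(\sigma_0(x))}-r_{\sigma_0(x)}=a_x^{(1)}-a_x^{(0)}$, all assertions follow.
\end{proof}

\subsection{The outer ring is almost regular}
The estimate \eqref{eq:tau} bounds the increments of the modulus in terms of $\kappa$. We now use the vertices of $H$ to bound $\kappa$ in terms of these increments, with a small constant. From here on, $\omega=\omega_k$.

\begin{proposition}\label{prop:regular}
After multiplying $z$ by a number of modulus $1$, we can identify $S$ with $\Z_k$ so that, for all $l\in\Z_k$,
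\begin{equation}\label{eq:regular}
 z_l=\omega^l\bigl(1+O(k^{-1})\bigr),\qquad
 z_{l+1}-z_l=\frac{2\pi i}{k}\,\omega^l\bigl(1+O(k^{-1/2})\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:tau} and Cauchy--Schwarz, every subset $U\subseteq S$ satisfies
\begin{equation}\label{eq:partial}
 \Bigl|\sum_{x\in U}\gamma_x-\frac{2\pi|U|}{k}\Bigr|\le C\sqrt{\frac{\kappa|U|}{k}}\le C\sqrt\kappa .
\end{equation}
The sum of the $\gamma_x$ over a cycle of $\tau$ is an integer multiple of $2\pi$. As $\kappa$ is small, \eqref{eq:partial} shows that it is nonnegative. The total is $2\pi$, so one cycle $\Gamma$ has sum $2\pi$ and all others have sum $0$. Applying the first inequality in \eqref{eq:partial} to $T=S\setminus\Gamma$, we obtain
\begin{equation}\label{eq:T}
 |T|\le C\kappa k .
\end{equation}

Suppose that $x,\tau(x),\ldots,\tau^{h-1}(x)$ are distinct elements of $\Gamma$, none of them extreme. By \eqref{eq:partial},
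\[
 \arg z_{\tau^s(x)}\equiv\arg z_x+\frac{2\pi s}{k}+O(\sqrt\kappa)\qquad(0\le s<|\Gamma|).
\]
Hence, unless $h\le Ck\sqrt\kappa$, there is an open arc of length at least $\pi h/k$ that contains none of the directions with $h\le s<|\Gamma|$. Every vertex of $H$ with direction in this arc has its index in $T$, because all extreme indices lie in $S$. Lemma~\ref{lem:hull}(ii) and \eqref{eq:T} then give
\[
 c_0n(\pi h/k)^2-1\le C\kappa k .
\]
In both cases $h<h_0$, where $h_0$ is an integer with $h_0\le Ck\sqrt{\kappa+k^{-1}}$. For small $\eta$ and large $n$ we have $h_0<k/2\le|\Gamma|$. Thus any $h_0$ consecutive elements of $\Gamma$ include an extreme one.

By Lemma~\ref{lem:hull}(i), every $x\in\Gamma$ now satisfies
\[
 1-r_x\le\frac{C_0}{n}+\sum_{s=0}^{h_0-1}\bigl|r_{\tau^{s+1}(x)}-r_{\tau^s(x)}\bigr| .
\]
Square, apply Cauchy--Schwarz, and sum over $\Gamma$. By \eqref{eq:tau},
\[
 \frac1k\sum_{x\in\Gamma}(1-r_x)^2\le\frac{C}{k^2}+\frac{2h_0^2}{k}\cdot\frac{C\kappa}{k}\le\frac C{k^2}+C(\kappa+k^{-1})\kappa .
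\]
The indices in $T$ contribute at most $C\kappa\eta^2$ to $v$, by \eqref{eq:S} and \eqref{eq:T}. Since $\kappa\le\eta^2+k^{-2}$, we conclude that
\[
 \kappa\le\frac C{k^2}+C\bigl(\eta^2+k^{-1}\bigr)\kappa .
\]
For small $\eta$ and large $n$, the last term can be absorbed. Therefore
\[
 \kappa\le\frac C{k^2}.
\]

By \eqref{eq:T}, the set $T$ is empty. So $\tau$ is a $k$-cycle, and we identify $S$ with $\Z_k$ so that $\tau(l)=l+1$. We also arrange that $z_0=1$, which is possible because $S$ contains an index of modulus $1$. The right side of \eqref{eq:tau} is now $O(k^{-3})$. Summing along the cycle with Cauchy--Schwarz gives
\[
 r_l=1+O(k^{-1}),\qquad \arg z_l\equiv\frac{2\pi l}{k}+O(k^{-1}),
\]
which is the first formula in \eqref{eq:regular}. Each single term of \eqref{eq:tau} is also $O(k^{-3})$, so
\[
 \frac{z_{l+1}}{z_l}=1+\frac{2\pi i}{k}+O(k^{-3/2}).
\]
This gives the second formula.
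\end{proof}

\subsection{An exact assignment problem}
For an injection $\sigma\colon\Z_k\to[n]$, put
\[
 Z(\sigma)=\sum_{l\in\Z_k}\omega^{-l}z_{\sigma(l)} .
\]
Let $Z_0$ be its value at the inclusion $\Z_k=S\subseteq[n]$. By \eqref{eq:regular}, $Z_0=k+O(1)\ne0$. At the \emph{rotation} $\sigma(l)=l+s$, the value is exactly $\omega^sZ_0$.

\begin{lemma}\label{lem:assignment}
Let $|\zeta|=1$. Every injection that maximizes $\re\bigl(\bar\zeta Z(\sigma)\bigr)$ is a rotation.
\end{lemma}

\begin{proof}
Precomposing $\sigma$ with a rotation multiplies $Z(\sigma)$ by a power of $\omega$. We may therefore assume that $|\arg\zeta|\le\pi/k$. Then $\arg(\bar\zeta\omega^{-l}z_l)=O(1/k)$ for each $l$, so
\[
 \re(\bar\zeta Z_0)\ge\sum_{l\in S}r_l-\frac Ck .
\]
Let $\sigma$ be a maximizer and put $\phi_l=\arg(\bar\zeta\omega^{-l}z_{\sigma(l)})\in(-\pi,\pi]$, with $\phi_l=0$ if $z_{\sigma(l)}=0$. Comparing $\sigma$ with the inclusion, we get
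\begin{equation}\label{eq:loss}
 \sum_{l\in S}\bigl(r_l-r_{\sigma(l)}\bigr)+\sum_{l\in S}r_{\sigma(l)}(1-\cos\phi_l)\le\frac Ck .
\end{equation}
If $\sigma(S)\ne S$, the first sum is at least $c_0K/k$, by \eqref{eq:S}. The constant in \eqref{eq:loss} does not depend on $K$, so this is impossible when $K$ is large. Hence $\sigma$ permutes $\Z_k$, and \eqref{eq:loss} gives $|\phi_l|\le Ck^{-1/2}$. By \eqref{eq:regular}, $\sigma$ lifts to a bijection $\tilde\sigma\colon\Z\to\Z$ with
\[
 \tilde\sigma(l+k)=\tilde\sigma(l)+k,\qquad |\tilde\sigma(l)-l|\le C\sqrt k .
\]

Suppose that $\tilde\sigma(l+1)<\tilde\sigma(l)$ for some $l$. Exchanging the values $\sigma(l)$ and $\sigma(l+1)$ changes $\bar\zeta Z(\sigma)$ by
\[
 \bar\zeta\bigl(\omega^{-l-1}-\omega^{-l}\bigr)\bigl(z_{\sigma(l)}-z_{\sigma(l+1)}\bigr)
 =\sum_{s=\tilde\sigma(l+1)}^{\tilde\sigma(l)-1}\bar\zeta\bigl(\omega^{-l-1}-\omega^{-l}\bigr)(z_{s+1}-z_s),
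\]
where indices of $z$ are read modulo $k$. Here
\[
 \bar\zeta\bigl(\omega^{-l-1}-\omega^{-l}\bigr)=-\frac{2\pi i}{k}\,\omega^{-l}\bigl(1+O(k^{-1})\bigr),
\]
and every $s$ in the sum satisfies $|s-l|\le C\sqrt k$. By \eqref{eq:regular}, each term equals $4\pi^2k^{-2}\bigl(1+O(k^{-1/2})\bigr)$ and so has positive real part. This contradicts maximality. Thus $\tilde\sigma$ is an increasing bijection of $\Z$, that is, a translation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By Lemma~\ref{lem:assignment}, the convex hull of all the numbers $Z(\sigma)$ has the same support function as the polygon $Z_0\Pi_k$. Hence these two convex sets coincide.

Let $\sigma$ be the random permutation of Theorem~\ref{thm:birkhoff}, restricted to $S$. Then
\[
 \E Z(\sigma)=\sum_{l\in\Z_k}\omega^{-l}(Pz)_l=\lambda Z_0 .
\]
Therefore $\lambda\in\Pi_k$. By hypothesis, $\lambda$ is neither an interior point nor a vertex of $\Pi_k$. So
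\[
 \lambda=(1-p)\omega^j+p\,\omega^{j+1}
\]
for some integer $j$ and some $0<p<1$.

Let $\zeta$ be the outer unit normal of $Z_0\Pi_k$ along the side containing $\lambda Z_0$. The expectation of $\re(\bar\zeta Z(\sigma))$ equals its maximum, so $\sigma$ is almost surely a maximizer. By Lemma~\ref{lem:assignment}, it is the rotation by $j$ or by $j+1$. The identity $\E Z(\sigma)=\lambda Z_0$ shows that these cases have probabilities $1-p$ and $p$. In particular, the random permutation preserves both $S$ and its complement, and $P$ has the stated form.

Finally, an open side of $\Pi_k$ lies in the interior of $\Pi_{2k}$. Hence $2k>n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\le n$. A convex combination $\sum_jp_j\omega_k^j$ is an eigenvalue of the doubly stochastic matrix $\bigl(\sum_jp_jR_k^j\bigr)\oplus I_{n-k}$. Thus $\Pi_k\subseteq\Omega_n$.

Conversely, let $\lambda\in\Omega_n$. If $|\lambda|=1$, then $\lambda$ is a root of unity of order at most $n$, and so lies in one of the polygons. If $|\lambda|<1$, then either $\lambda$ is an interior point of one of $\Pi_3,\ldots,\Pi_n$, or Theorem~\ref{thm:rigid} places it on a side of one of them.
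\end{proof}

\section{Applications to digraphs}\label{sec:digraphs}

\subsection{Eulerian digraphs}
\begin{proof}[Proof of Corollary~\ref{cor:digraph}]
Let $P=D^{-1}A$ and $m_x=d_x/\gcd_y(d_y)$. Replace each vertex $x$ by $m_x$ copies $(x,a)$, and define an $N\times N$ matrix by
\[
 \widetilde P_{(x,a),(y,b)}=\frac{P_{xy}}{m_y}.
\]
Its row sums are $1$. Its column sums are $\sum_xm_xP_{xy}/m_y=\sum_xA_{xy}/d_y=1$, because $G$ is Eulerian. If $Pz=\lambda z$, then the vector $(x,a)\mapsto z_x$ is an eigenvector of $\widetilde P$ for $\lambda$. Adding an identity block shows that $\lambda\in\Omega_n$. Since $\Pi_1,\Pi_2\subseteq\Pi_4$, Theorem~\ref{thm:main} and Lemma~\ref{lem:polygon} give \eqref{eq:gap}.
\end{proof}

\subsection{Eigenmaps and vertex-transitive digraphs}
\begin{proof}[Proof of Proposition~\ref{prop:eigenmap}]
We first note that
\begin{equation}\label{eq:product-one}
 \frac{\zeta_1+\cdots+\zeta_n}{n}\in\Pi_n\qquad\text{whenever }|\zeta_l|=1\text{ for all $l$ and }\zeta_1\cdots\zeta_n=1 .
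\end{equation}
Indeed, $f(l)=n^{-1/2}\zeta_1\cdots\zeta_l$ defines a unit vector on $\Z_n$, and the average equals $\ip f{R_nf}$.

Let $u$ be a unit eigenmap. By Theorem~\ref{thm:birkhoff},
\[
 \lambda=\E\,\frac1n\sum_{x}\ip{u(x)}{u(\sigma(x))}.
\]
Fix a permutation, with cycle lengths $l_1,\ldots,l_s$. The sum over a cycle of length $l$ is a value of the quadratic form of $R_l\otimes I$ at a vector of squared norm $l$, so it lies in $l\,\Pi_l$. Hence the whole sum is a convex combination of numbers $l_1\zeta_1+\cdots+l_s\zeta_s$ with $\zeta_a^{l_a}=1$. Each such number is a sum of $n$ unimodular numbers with product $1$, and so lies in $n\Pi_n$ by \eqref{eq:product-one}. Taking the expectation gives $\lambda\in\Pi_n$.

A vertex-transitive digraph is regular, and each eigenspace of its matrix $P$ is invariant under all automorphisms. The orthogonal projection onto the eigenspace therefore has constant diagonal. If $f_1,\ldots,f_r$ is an orthonormal basis of the eigenspace, then $\sqrt{n/r}\,(f_1,\ldots,f_r)$ is a unit eigenmap.
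\end{proof}

\section{Sharpness of the bounds}\label{sec:sharp}

The first example shows that regular digraphs approach the bound \eqref{eq:gap} in every direction.

\begin{example}[Cayley digraphs of cyclic groups]\label{ex:cayley}
Let $3\le k\le n$ and $0\le a\le d$ with $d\ge1$. Take the Cayley digraph of $\Z_k$ with $d-a$ copies of the generator $j$ and $a$ copies of the generator $j+1$. Add $n-k$ vertices with $d$ loops each. This is a $d$-regular digraph on $n$ vertices, and it has the normalized eigenvalue
\[
 \Bigl(1-\frac ad\Bigr)\omega_k^j+\frac ad\,\omega_k^{j+1}.
\]
Such numbers are dense in the boundary of $\Pi_k$. Hence no larger continuous function of $\theta$ can replace the right side of \eqref{eq:gap}.
\end{example}

The second example shows that the condition on the column sums is needed in every large dimension.

\begin{example}[A cycle with one chord]\label{ex:wielandt}
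Add the edge $n\to2$ to the directed cycle $1\to2\to\cdots\to n\to1$. Every solution of $\lambda^n=(1+\lambda)/2$ is a normalized eigenvalue, with eigenvector $z_x=\lambda^{x-1}$. Put $N=n-\frac12$. For large $n$, the map
\[
 w\longmapsto\frac{2\pi i+\log\cosh(w/2)}{N}
\]
is a contraction of the disc $|w|\le10/n$. Its fixed point is
\[
 w=\frac{2\pi i}{N}-\frac{\pi^2}{2N^3}+O(n^{-5}),
\]
and $\lambda=e^w$ solves the eigenvalue equation. Thus
\[
 1-|\lambda|=(1+o(1))\,\frac{\pi^2}{2n^3},\qquad \theta=\frac1N+O(n^{-5}).
\]
For $1\le k\le n$, the distance from $k/N$ to the integers is at least $1/(2N)$. Every polygon $\Pi_k$ with $k\le n$ is contained in one with $n/2<k\le n$, so only these values matter in \eqref{eq:gap}. By \eqref{eq:gk-bounds},
\[
 \min_{3\le k\le n}g_k(\theta)\ge(1+o(1))\,\frac{\pi^2}{n^3}.
\]
Hence a single extra edge produces a gap that is asymptotically at most half of what any regular digraph on $n$ vertices allows in the same direction.
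\end{example}

\begin{remark}
By the counterexample of Mashreghi and Rivard~\cite{MR}, some restriction on $n$ is necessary in Theorem~\ref{thm:main}, and $n_0\ge6$. The computations in~\cite{HJL} suggest that $n=5$ may be the only exception. Our proof absorbs error terms using the size of $k$, and it does not decide this question.
\end{remark}

\end{document}
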